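\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\ca}{\mathsf{a}}
\newcommand{\cb}{\mathsf{b}}
\DeclareMathOperator*{\Av}{Av}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Schr\"odinger means along fractal sets]{On pointwise convergence of Schr\"odinger means along fractal sets of times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every dimension $d$ and up to the endpoint, the Sobolev regularity which guarantees almost everywhere convergence of Schr\"odinger means along all sequences or sets of times of Assouad dimension $\beta$. The critical exponent is
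\[\max\Big\{\frac{\beta(d-1+\beta)}{2(d-1+2\beta)},\ \frac{\beta d}{2(d+2\beta)}\Big\},\]
and it is the exact threshold for each Cantor set in an integer base. For the middle third set and $d=1$ it equals $\log 2/(4\log 3)$. We prove the corresponding local and global maximal estimates. On the line we also find the critical exponent in terms of the quasi-Assouad dimension, which turns out to be different.
\end{abstract}

\maketitle

\section{Introduction}

For $a>0$ and a Schwartz function $f$ on $\R^d$ let
\[S^af(x,t)=(2\pi)^{-d}\int_{\R^d}e^{i(x\cdot\xi+t|\xi|^a)}\widehat f(\xi)\,d\xi .\]
Carleson asked for which $s$ one has $S^2f(x,t)\to f(x)$ a.e., as $t\to0$, for all $f\in H^s(\R^d)$. The critical exponent is $\frac d{2(d+1)}$. For $d=1$ this is due to Carleson \cite{Ca} and Dahlberg and Kenig \cite{DK}. For $d\ge2$ it is due to Bourgain \cite{B16}, Du, Guth and Li \cite{DGL}, and Du and Zhang \cite{DZ}; the endpoint is treated in the recent preprints \cite{OA}.

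Less regularity may be needed if $t$ tends to zero through a prescribed set $E$, and the problem is to find out how much. Dimou and Seeger \cite{DS} solved it on the line for convex sequences, where the answer is given by membership in a Lorentz space $\ell^{r,\infty}$. The class $\ell^{r,\infty}$ was then studied in higher dimensions in \cite{CKKL} and \cite{LWY}, and the second paper shows that the resulting exponent is optimal for this class. In these works the maximal estimate for a full interval is used where the sequence is dense, and the remaining times are counted.

For a set which is equally thin at all scales such a splitting gains nothing. Sj\"olin and Str\"omberg \cite{SS} proved convergence along Cantor sets of dimension $\beta$ when $s>a\beta/2$. For $a=2$, Lee's localization in time \cite{Le} and the results above improve this to $s>\min\{\frac\beta2,\frac d{2(d+1)}\}$. We know of no better result in the literature. We shall see that this condition is not sharp for any $0<\beta<1$, and we find the sharp one.

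Let $N(E,\delta)$ be the least number of intervals of length $\delta$ which cover $E$. The Assouad dimension $\dim_AE$ is the infimum of all $\beta$ such that
\[N(E\cap I,\delta)\le C(|I|/\delta)^\beta\]
for all intervals $I$ and $0<\delta\le|I|$. For $0<\beta\le1$ put
\[s_d(\beta)=\max\Big\{\frac{\beta(d-1+\beta)}{2(d-1+2\beta)},\ \frac{\beta d}{2(d+2\beta)}\Big\}.\]
The second term is the larger one only if $d=1$ and $\beta<1/2$.

\begin{theorem}\label{suff}
Let $a>1$ and $d\ge1$, or let $0<a<1$ and $d=1$. Let $E\subset[0,1]$ and $\dim_AE\le\beta$.

(i) If $s>\min\{a,1\}s_d(\beta)$, then for all sets $B$ of diameter at most $1$
\begin{equation}\label{loc}
\big\|\sup_{t\in E}|S^af(\cdot,t)|\big\|_{L^2(B)}\le C\|f\|_{H^s},
\end{equation}
and for every $f\in H^s$ we have $S^af(x,t)\to f(x)$ a.e. as $t\to0$ in $E$.

(ii) If $s>a\,s_d(\beta)$, then \eqref{loc} holds with $\R^d$ in place of $B$.
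\end{theorem}

Here $S^af$ is the sum of its Littlewood--Paley series, which for almost every $x$ converges uniformly in $t\in E\cup\{0\}$.

By a \emph{Cantor set of dimension $\beta$} we mean a set $\{\sum_{l\ge1}d_lq^{-l}:d_l\in\mathcal D_l\}$, where $q\ge2$ is an integer, $0\in\mathcal D_l\subset\{0,\dots,q-1\}$, and $\prod_{l_1<l\le l_2}\#\mathcal D_l\approx q^{\beta(l_2-l_1)}$ uniformly in $l_1<l_2$. Such sets exist for every $\beta\in(0,1]$ and have Assouad dimension $\beta$.

\begin{theorem}\label{nec}
Assume one of the following.

(a) $a=2$, $d\ge1$, and $E$ is a Cantor set of dimension $\beta$.

(b) $a\ne1$, $d=1$, $\beta\ge1/2$, and $E\subset[0,1]$ is an Ahlfors $\beta$-regular set containing $0$.

If $0\le s<\min\{a,1\}s_d(\beta)$, then there are $t_n\in E$ decreasing to $0$ and $f\in H^s$ such that $S^af(x,t_n)$ diverges on a set of positive measure. If $s<a\,s_d(\beta)$, then the estimate in Theorem \ref{suff}(ii) fails.
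\end{theorem}

\begin{corol}
Let $a=2$ and $\beta=\log2/\log3$. The critical Sobolev exponent for a.e. convergence along the middle third Cantor set is $\frac{\beta(d-1+\beta)}{2(d-1+2\beta)}$. This is $0.157\ldots$ on the line and $0.227\ldots$ in the plane.
\end{corol}

Since endpoints are not at issue, one may expect that a factor $\delta^{-\eps}$ in the covering condition is harmless. It is not. Recall that $E$ has quasi-Assouad dimension at most $\gamma$ if $N(E\cap I,\delta)\le C_\eps\delta^{-\eps}(|I|/\delta)^\gamma$ for all $\eps>0$ and $0<\delta\le|I|\le1$.

\begin{theorem}\label{quasi}
Let $a=2$, $d=1$, $0<\gamma\le1$, and $s^*=\max\{\frac\gamma4,\min\{\frac\gamma2,\frac16\}\}$. If $s>s^*$, the conclusions of Theorem \ref{suff}(i) hold for every $E\subset[0,1]$ of quasi-Assouad dimension at most $\gamma$. If $0\le s<s^*$, they fail for some decreasing sequence of quasi-Assouad dimension at most $\gamma$.
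\end{theorem}

Note that $s^*>s_1(\gamma)$ exactly when $\gamma<2/3$.

\begin{remarks}
(i) For $E=[0,1]$ Theorem \ref{suff} is the maximal estimate of Du and Zhang. Our proof does not use it, nor does it use decoupling or multilinear restriction. We measure how much a solution concentrates at each scale. If the times branch at scale $K^p$ and the frequencies branch at scale $K^{-j}$, then the relevant points are evenly spread at scale $K^{p-j}$, in the directions in which the frequencies branch. This turns the maximal estimate into an inequality for sums of sets of scales.

(ii) Several ingredients have well known models. Significant caps and their span come from Bourgain and Guth \cite{BG}. Sets of branching scales occur in the work of Bourgain \cite{B03} and Hochman \cite{Ho}, and point-line pairs are studied on a grid of scales in \cite{CPZ}. Lemma \ref{inv} is a finitary version of the commutator argument of Einsiedler and Katok \cite{EK}. Lemma \ref{mann} is a continuous form of an inequality of Besicovitch and Mann, see \cite{Ma}. The examples for Theorem \ref{nec} adapt those of \cite{DK}, \cite{B16} and \cite{LR}. We also mention an entropy proof of decoupling in $\R^3$ \cite{Ent} and Schippa's decoupling inequalities for fractal sets of times \cite{Sc}; neither is used here.

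(iii) We do not treat the endpoints. For $a\ne2$ we prove sharpness only in case (b). The exact threshold for an individual sequence such as $n^{-2}$, in dimensions $d\ge2$, is not determined by our results.
\end{remarks}

\subsection*{\it This paper}
Theorem \ref{suff} is proved in \S\ref{upper} and Theorem \ref{nec} in \S\ref{lower}. The quasi-Assouad dimension is considered in \S\ref{qA}. The appendix \S\ref{app} contains the inequality for sumsets which is needed in \S\ref{upper}.

\section{Upper bounds for maximal functions}\label{upper}

Let $\Phi$ be smooth and real valued on $[0,1]^d$. Assume that $\|\Phi''-\mathrm{Id}\|\le1/100$ and that $\Phi''$ is $1$-Lipschitz in the operator norm. Write $e(y)=e^{2\pi iy}$ and
\[u(x,t)=\int_{[0,1)^d}e(x\cdot\xi-t\Phi(\xi))g(\xi)\,d\xi,\qquad\|g\|_2=1.\]
For $0<\gamma\le\beta\le1$ let
\[\kappa=\max\Big\{\frac{\beta(d-1+\gamma)}{d-1+2\beta},\frac{\beta d}{d+2\beta}\Big\},\qquad\zeta=1-\frac\kappa\beta .\]
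Then $0\le\zeta<1$ and
\begin{equation}\label{zeta}
(d-1)\zeta+\gamma\le2\kappa,\qquad d\zeta\le2\kappa.
\end{equation}

\begin{prop}\label{main}
For every $\kappa'>\kappa$ there is $\eps'>0$, independent of $C_0$, with the following property. If $R\ge1$, $F\subset[0,R]$ and
\begin{equation}\label{cover}
N(F\cap I,r)\le C_0\min\{(|I|/r)^\beta,\,R^{\eps'}(|I|/r)^\gamma\},\qquad1\le r\le|I|,
\end{equation}
then $\int_{\R^d}\sup_{t\in F}|u(x,t)|^2dx\le CR^{\kappa'}$, with $C$ independent of $R$, $F$ and $g$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{suff}]
After a slight increase of $\beta$, if $\beta<1$, we may assume that the covering condition holds with exponent $\beta$. Take $\gamma=\beta$, so that $\kappa=2s_d(\beta)$. Let $\widehat f$ be supported where $|\xi|\approx\la\ge1$. The Hessian of $|\xi|^a$ is definite. We rescale and cut the annulus into $O(1)$ small pieces. On each piece, affine changes of $\xi$, of $x$ and of $t$, and possibly a complex conjugation, lead to a phase $\Phi$ as above. Hence, for intervals with $|I|\ge\la^{-a}$,
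\[\big\|\sup_{t\in E\cap I}|S^af(\cdot,t)|\big\|_{L^2(\R^d)}\lesssim(\la^a|I|)^{\kappa'/2}\|f\|_2 .\]
Take $I=[0,1]$ and sum over dyadic $\la$; low frequencies are handled by Sobolev embedding in $t$. This gives (ii), and \eqref{loc} for $a<1$.

For $a>1$ we localize in time as in \cite{Le}. Linearize the supremum by a function $t(x)$, and divide $[0,1]$ into consecutive intervals $I_\nu$ of length $\la^{1-a}$. Let $T_\nu$ be the linearized operator, with a smooth cutoff to $|\xi|\approx\la$, restricted to $\{x\in B:t(x)\in I_\nu\}$. These sets are disjoint. For $|\nu-\nu'|\ge C$ integration by parts shows that the kernel of $T_\nu T_{\nu'}^*$ is $O(\la^{-1})$. Thus $\|\sum_\nu T_\nu\|^2\lesssim1+\max_\nu\|T_\nu\|^2\lesssim\la^{\kappa'}$, which gives \eqref{loc}. In all cases the Littlewood--Paley series converges uniformly on $E\cup\{0\}$ for almost every $x$. Its terms are continuous in $t$, and the convergence statement follows.
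\end{proof}

We turn to Proposition \ref{main}. It suffices to bound
\[A=\sum_{z\in X}|u(z)|^2,\]
where $X\subset\R^d\times F$ is finite and has at most one point over each lattice unit cube of $\R^d$. We may assume $A>0$.

We choose large integers $1/\eps$, $J$, $K$, $n$, in this order, and put $\eps'=\eps/J$. Enlarging $R$ by a bounded factor we may assume that $R=K^{2n}$, that $F\subset[0,R)$, and that $\eps n/J$ is an integer. \emph{In the rest of this section logarithms are to base $K$. Unless stated otherwise, implicit constants may depend on $d,\Phi,C_0,\eps,J$, but not on $K$ or $n$.} The $K$-adic cube or interval of side $K^i$ containing $y$ is denoted by $[y]_i$.

\subsection*{\it One step of the frequency decomposition}
A cube of level $j$ is a $K$-adic cube $\tau\subset[0,1)^d$ of side $K^{-j}$. Let $\xi_\tau$ be its lower corner, let $v_\tau=\nabla\Phi(\xi_\tau)$, and let $u_\tau$ be the part of $u$ coming from $\tau$. We ignore cubes with $u_\tau=0$. For $z=(x,t)$ put
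\[\|z\|_\tau=K^{-j}|x-tv_\tau|+K^{-2j}|t|,\qquad
M_\tau(z)=K^{-j(d+2)}\int|u_\tau(z+z')|^2e^{-\|z'\|_\tau^{1/2}}dz'.\]
Then
\begin{equation}\label{M}
\begin{gathered}
M_\tau(z+z')\le e^{\|z'\|_\tau^{1/2}}M_\tau(z),\qquad|u_\tau|^2\lesssim M_\tau,\\
\int M_\tau(x,t)\,dx\lesssim\|g\|_{L^2(\tau)}^2.
\end{gathered}
\end{equation}
For the second inequality, note that after a modulation and a linear change of variables $u_\tau$ has spectrum in a fixed ball. Reproduce it with a Gevrey cutoff whose Fourier transform is $O(e^{-|z|^{2/3}})$, and use the Cauchy--Schwarz inequality.

If $\sigma$ is a child of $\tau$ then $\|z\|_\sigma\le\|z\|_\tau/4$, since $K$ is large. Summing over the children, put
\[\Sigma_\tau=\sum_\sigma M_\sigma,\qquad\Gamma_\tau=M_\tau/\Sigma_\tau .\]
By \eqref{M}, $\Gamma_\tau$ varies by a bounded factor on sets of bounded $\|\cdot\|_\tau$-diameter.

Call $\sigma$ \emph{significant} at $z$ if $M_\sigma(z)\ge K^{-2d}\Sigma_\tau(z)$. Let $\mathcal S\subset\Z^d$ be the set of all $K^{j+1}(\xi_\sigma-\xi_{\sigma'})$ with $\sigma,\sigma'$ significant at $z$. Let $C_1=300d^2$. Choose $0\le\ell\le d$ and $e_1,\dots,e_\ell\in\mathcal S$ maximizing $C_1^{-\ell}|e_1\wedge\dots\wedge e_\ell|$, the empty product being $1$, and let $V$ be their span. Since neither adding nor deleting a vector increases this quantity,
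\begin{equation}\label{span}
\operatorname{dist}(e,V)\le C_1\quad(e\in\mathcal S),\qquad\Big|\sum_\nu c_\nu e_\nu\Big|\ge C_1\max_\nu|c_\nu|.
\end{equation}
Let $\pi_V$ be the orthogonal projection onto $V$. In each Grassmannian fix a finite $1/20$-net for the metric $\|\pi_V-\pi_W\|$, and call its elements \emph{types}. Let $\fv(z,\tau)$ be a type within $1/20$ of $V$. A subspace $W$ is \emph{close} to a type $\fv$ if $\|\pi_W-\pi_\fv\|\le1/10$; then $\dim W=\dim\fv$. We write $\Av$ for an average with respect to Lebesgue measure.

\begin{lemma}\label{step}
Let $\tau$ have level $i$, and suppose that $\|z_0-z_1\|_\sigma\lesssim1$ for its children $\sigma$. For every subspace $W$ of $\R^d$,
\[\Av_{w\in W,\ |w|\le K^{i+1}}\Gamma_\tau(z_0+(w,0))\lesssim\min\{K^{d-\dim W},K^{\dim\fv(z_1,\tau)}\}.\]
If $W$ is close to $\fv(z_1,\tau)$, the average is $O(1)$.
\end{lemma}

\begin{proof}
Take $\psi\ge0$ on $\R^d$ with compact spectrum, $\psi\ge1$ on the unit ball, and $\psi(x)\lesssim e^{-2|x|^{1/2}}$. Fix $z'$, and regard the $u_\sigma(z_0+z'+(w,0))$ as functions of $w\in W$. By \eqref{M} their squared moduli are
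\[\lesssim M_\sigma(z_1)\exp\big(\tfrac12\|z'\|_\tau^{1/2}+|K^{-i-1}w|^{1/2}\big).\]
Two of them are orthogonal for the weight $\psi(K^{-i-1}w)$, unless $|\pi_W(\xi_\sigma-\xi_{\sigma'})|\le CK^{-i-1}$. Use this for the children which are significant at $z_1$. For the others use the Cauchy--Schwarz inequality, noting that they contribute at most $K^{-d}\Sigma_\tau(z_1)$ to $\Sigma_\tau(z_1)$. We get
\[\Av_w|u_\tau(z_0+z'+(w,0))|^2\lesssim\mu\,\Sigma_\tau(z_1)e^{\frac12\|z'\|_\tau^{1/2}},\qquad\mu=\#\{e\in\mathcal S:|\pi_We|\le C\}.\]
Integrating in $z'$, and using that $\Sigma_\tau(z_0+(w,0))\approx\Sigma_\tau(z_1)$, we see that the average in the lemma is $O(\mu)$. Clearly $\mu\lesssim K^{d-\dim W}$, and $\mu\le\#\mathcal S\lesssim K^{\dim V}$ by \eqref{span}. If $W$ is close to $\fv(z_1,\tau)$, then $|\pi_Wv|\ge|v|/2$ for $v\in V$. By \eqref{span} the vectors counted by $\mu$ then have length $O(1)$.
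\end{proof}

\subsection*{\it A random point and a random frequency}
Choose $z=(x,t)\in X$ with probability $|u(z)|^2/A$. Put $\tau_0=[0,1)^d$. For $j<n$, given $z$ and $\tau_j$, let $\tau_{j+1}$ be the child $\sigma$ of $\tau_j$ with probability $M_\sigma(z)/\Sigma_{\tau_j}(z)$. Let $\xi=\xi_{\tau_n}$, and for $j>n$ let $\tau_j$ be the cube of level $j$ containing $\xi$. Put $\fv_j=\fv(z,\tau_j)$ for $j<n$.

For random variables $U,U'$ on this finite probability space, let $\iota(U|U')$ be the random variable $-\log\bP(U|U')$, evaluated at the observed values. It is nonnegative and satisfies the chain rule pointwise. Its mean is the conditional entropy.

Write $Y\preceq Y'$ if $\bE K^{c(Y-Y')}\lesssim1$ for some $c\gtrsim1$. Boundedly many such relations may be added, by H\"older's inequality, and $Y\preceq Y'$ implies
\begin{equation}\label{tail}
\bP(Y>Y'+y)\lesssim K^{-cy},\qquad\bE(Y-Y')_+\lesssim1/\ln K.
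\end{equation}
If $q\ge0$ and $\sum_yq(y,y')\lesssim1$ for each $y'$, then $\bE[q(U,U')/\bP(U|U')]\lesssim1$, and so
\begin{equation}\label{gibbs}
\iota(U|U')\preceq-\log q(U,U').
\end{equation}
In particular $\iota(U|U',U'')\preceq\iota(U|U')$. Also $\iota(U|U')\preceq\log L$ if each value of $U'$ allows $O(L)$ values of $U$.

For $0\le k\le n$ define the wave packet $Q_k=(\tau_k,[t]_{2k},[x-tv_{\tau_k}]_k)$ and
\[\alpha_k=\sum_{0\le i<k}\log\Gamma_{\tau_i}(z)+\iota(z|Q_k)-dk.\]

\begin{lemma}\label{alpha}
We have $\alpha_0\preceq0$, $\log A\preceq\alpha_n$, and for $0\le l<n$
\[\alpha_{l+1}-\alpha_l\preceq\iota([t]_{2l}|Q_{l+1})\preceq2\beta .\]
\end{lemma}

\begin{proof}
Given $Q_0$ there are $O(1)$ possibilities for $z$, so $\alpha_0\preceq0$. By construction $\log A=\log|u(z)|^2+\iota(z)$, and
\[\log M_{\tau_i}(z)=\log\Gamma_{\tau_i}(z)+\iota(\tau_{i+1}|z,\tau_i)+\log M_{\tau_{i+1}}(z).\]
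Hence $\log A\preceq\alpha_n+\iota(Q_n)+\log(K^{dn}M_{\tau_n}(z))$. There is only one interval $[t]_{2n}$. So by \eqref{M} the sum of $K^{dn}\sup_{Q_n}M_{\tau_n}$ over all values of $Q_n$ is $O(1)$, and \eqref{gibbs} gives $\log A\preceq\alpha_n$. Next,
\[\iota(z|Q_{l+1})\preceq\iota([t]_{2l}|Q_{l+1})+\iota(Q_l|Q_{l+1},[t]_{2l})+\iota(z|Q_l).\]
Given $Q_{l+1}$ and $[t]_{2l}$, the point $x-tv_{\tau_l}$ lies in a ball of radius $O(K^{l+1})$. By Lemma \ref{step} with $W=\R^d$, the sum of $K^{-d}\sup_{Q_l}\Gamma_{\tau_l}$ over the possible $Q_l$ is $O(1)$. Thus the middle term is $\preceq d-\log\Gamma_{\tau_l}(z)$. This gives the bound for $\alpha_{l+1}-\alpha_l$. The last relation follows from \eqref{cover}.
\end{proof}

The scales at which the time branches form the random set
\[\Lambda=\{0\le l<n:\iota([t]_{2l}|Q_{l+1})>\eps\}.\]

Now fix a positive multiple $k\le n$ of $\eps n$; the following objects depend on $k$. For $0\le i\le2k$ and $0\le j\le j'\le k$ put
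\begin{gather*}
B_{i,j}=\big(\tau_j,\ [t]_{\min\{i+j,2k\}},\ [x-tv_{\tau_j}]_i\big),\\
r_i(j,j')=\iota(\tau_{j'}|B_{i+1,j})-\iota(\tau_{j'}|B_{i,j})\qquad(i<2k).
\end{gather*}
We think of $B_{i,j}$ as a box in $\R^{d+1}$ labelled by $\tau_j$. It determines $B_{i+1,j}$, so $0\preceq r_i(j,j')$. Note that $B_{k,k}=Q_k$. Define the concentration $g_i$ at scale $K^i$ by
\begin{alignat*}{3}
g_i&=\log\Gamma_{\tau_i}(z),&\qquad d_i&=\dim\fv_i&\qquad&(0\le i<k),\\
g_i&=d-\iota(B_{i,k}|B_{i+1,k}),&d_i&=d&&(k\le i<2k).
\end{alignat*}
With $j_\nu=\nu k/J$ put
\[h_i=g_i-\sum_{0\le\nu<J}r_i(j_\nu,j_{\nu+1}).\]
This is the part of the concentration which is still visible when the frequency is forgotten. By Lemma \ref{step} with $W=\{0\}$ we have $h_i\preceq d_i$.

\begin{lemma}\label{ball}
For all integers $\eta\in[k,2k]$,
\[\alpha_k\preceq\sum_{0\le i<\eta}h_i+\gamma(2k-\eta)+2\eps n .\]
\end{lemma}

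\begin{proof}
By the chain rule,
\begin{equation}\label{chain}
\alpha_k=\sum_{i<\eta}g_i+\iota(z)+\iota(\tau_k|z)-\iota(B_{\eta,k})-d\eta.
\end{equation}
Let $j=j_\nu$, $j'=j_{\nu+1}$, and $b_\nu=\min\{\eta+j',2k\}-\min\{\eta+j,2k\}$. Given $B_{\eta,j'}$, there are $O(R^{\eps'}K^{\gamma b_\nu})$ choices for the time interval of $B_{\eta,j}$. Each of them determines $x-tv_{\tau_j}$ up to $O(K^\eta)$. Therefore
\begin{align*}
\sum_{i<\eta}r_i(j,j')&=\iota(\tau_{j'}|B_{\eta,j})-\iota(\tau_{j'}|B_{0,j})\\
&\preceq\iota(B_{\eta,j'})-\iota(B_{\eta,j})+\gamma b_\nu+2\eps'n-\iota(\tau_{j'}|z,\tau_j).
\end{align*}
Sum in $\nu$, using $\sum b_\nu=2k-\eta$, and insert the result in \eqref{chain}. This gives the assertion with the additional term $\iota(z|B_{\eta,0})-d\eta$. That term is $\preceq0$, because $B_{\eta,0}$ contains $O(K^{d\eta})$ points of $X$.
\end{proof}

\subsection*{\it Test functions}
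Fix $i<2k$ and a type $\fv$. Put $\delta_i(\fv)=0$ if $i<k$ and $\fv_i=\fv$, and put $\delta_i(\fv)=d-\dim\fv$ otherwise. For $\tau$ of level $j\le k$ let
\[\mathbb B_\tau=\{(x,t):|x-tv_\tau|<K^i,\ |t|<K^{\min\{i+j,2k\}}\}.\]
A nonrandom function $\varphi\ge0$ on $\R^{d+1}$ is \emph{$\tau$-admissible} if, for all $z_0$ and all $W$ close to $\fv$,
\[\Av_{w\in W,\ |w|\le K^{i+1}}\ \sup_{z_0+(w,0)+\mathbb B_\tau}\varphi\ \lesssim1.\]
By a covering argument $\mathbb B_\tau$ may be replaced by a bounded dilate. If $\sigma\subset\tau$ then $\mathbb B_\tau\subset C\mathbb B_\sigma$, so $\sigma$-admissible functions are $\tau$-admissible.

\begin{lemma}\label{test}
Let $j\le\min\{i,k\}$, and let $j^*$ be the least $j_\nu\ge j$. There are $\tau$-admissible functions $\varphi_\tau$, indexed by the cubes of level $j$, such that
\[h_i-\delta_i(\fv)\preceq\log\varphi_{\tau_j}(z)+r_i(j,j^*).\]
\end{lemma}

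\begin{proof}
We first find $\tau$-admissible functions $\varphi_\tau$, for $\tau$ of level $i_0=\min\{i,k\}$, with $\log\varphi_{\tau_{i_0}}(z)=g_i-\delta_i(\fv)$. If $i<k$, let $\varphi_\tau$ equal $\Gamma_\tau$ where $\fv(\cdot,\tau)=\fv$, and $K^{\dim\fv-d}\Gamma_\tau$ elsewhere. This is admissible by Lemma \ref{step}: use the last assertion if the region involved contains a point of type $\fv$, and the first assertion otherwise. If $i\ge k$, let $\varphi_\tau$ equal $K^{\dim\fv}\bP(B_{i,k}|B_{i+1,k})$ on each box $B_{i,k}$ with label $\tau$, and $0$ on boxes of probability zero. This is admissible because only $O(1)$ boxes $B_{i+1,k}$ are involved in an average, and each $B_{i,k}$ is met for a proportion $O(K^{-\dim\fv})$ of the $w$.

Next let $j_-\le j_+$. Suppose that for each $\sigma$ of level $j_+$ we have a function $\varphi_\sigma$ which is admissible for the ancestor of $\sigma$ of level $j_-$. For $\tau$ of level $j_-$ define $\varphi_\tau$ on each box $B=B_{i,j_-}$ with label $\tau$ by
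\[\varphi_\tau=\sum_{\sigma\subset\tau}\bP(\tau_{j_+}=\sigma\,|\,B_{i+1,j_-})\,\sup_B\varphi_\sigma ,\]
and by $0$ if $B_{i+1,j_-}$ has probability zero. This is $\tau$-admissible, since each average involves only $O(1)$ different systems of coefficients, each of sum at most $1$. The terms of the sum, divided by $\varphi_\tau$, form a probability vector which depends only on $B$. Hence \eqref{gibbs} gives
\[\log\varphi_{\tau_{j_+}}(z)\preceq\log\varphi_{\tau_{j_-}}(z)+r_i(j_-,j_+).\]
Let $j_\nu$ be the least grid point with $j_\nu\ge i_0$, and give each cube of level $j_\nu$ the function of its ancestor of level $i_0$. Apply the preceding step along $j_\nu,j_{\nu-1},\dots,j^*,j$. There are at most $J+1$ steps, and the unused terms $r_i$ in the definition of $h_i$ are $\succeq0$.
\end{proof}

\subsection*{\it Approximate invariance}
Let $m=\lfloor n^{1/4}\rfloor$ and $\rho=K^{-2d-7}$. For $0\le p\le2n$ and $0\le j\le n$, let $t_p$ be the left endpoint of $[t]_p$, and introduce the rescaled variables
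\[T=K^{-p}(t-t_p),\quad\Xi=K^j(\nabla\Phi(\xi)-v_{\tau_j}),\quad Y=K^{j-p}\big(x-(t-t_p)v_{\tau_j}\big).\]
Then $T,\Xi=O(1)$, and $Y-T\Xi=K^{j-p}(x-(t-t_p)\nabla\Phi(\xi))$. For a vector $\omega$ to be chosen put
\[G_{p,j}=\big(\tau_j,\ [t]_p,\ [K^{p-j}Y+\omega]_{p-j+m}\big).\]

Condition on an atom of $G_{p,j}$. A \emph{time cell} $\ca$ is a $K$-adic subinterval of $[t]_p$ of relative length $\rho$. A \emph{frequency cell} $\cb$ is a $K$-adic subcube of $\tau_j$ of relative side $\rho$. Let $T_\ca$ and $\Xi_\cb$ be the values of $T$ and $\Xi$ at their lower corners. A cell is \emph{heavy} if it contains $t$, respectively $\xi$, with conditional probability at least $\rho^{d+1}$. The other cells of either kind have total conditional probability at most $\rho$. Let $\mathcal L$ be the class of $1$-Lipschitz functions $\chi:\R^d\to[0,1]$.

\begin{lemma}\label{inv}
One can choose $\omega$, and declare some atoms regular, so that for fixed $K$
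\[\sum_{p,j}\bP(G_{p,j}\text{ is not regular})=o(n^2),\qquad n\to\infty,\]
and so that the following holds conditionally on each regular atom. If $\ca,\ca',\cb,\cb'$ are heavy and $w=(T_\ca-T_{\ca'})(\Xi_\cb-\Xi_{\cb'})$, then
\begin{equation}\label{period}
|\bE\chi(Y+w)-\bE\chi(Y)|\lesssim\rho,\qquad\chi\in\mathcal L.
\end{equation}
\end{lemma}

\begin{proof}
Conditionally on an event on which $\tau_j$ and $[t]_p$ are constant, let $\Delta_1$ and $\Delta_2$ be the suprema, over all cells and all $\chi\in\mathcal L$, of
\begin{gather*}
\big|\bE[1_\ca1_\cb\,\chi(Y)]-\bP(\cb)\,\bE[1_\ca\,\chi(Y)]\big|,\\
\big|\bE[1_\ca1_\cb\,\chi(Y-T\Xi)]-\bP(\ca)\,\bE[1_\cb\,\chi(Y-T\Xi)]\big|,
\end{gather*}
respectively. Call an atom of $G_{p,j}$ regular if $\Delta_1+\Delta_2\le\rho^{2d+3}$.

To show that most atoms are regular consider, for all integers $p$ and $j\ge0$,
\begin{align*}
G'_{p,j}&=\big(\tau_j,[t]_p,[x-tv_{\tau_j}+\omega]_{p-j+m}\big),\\
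G''_{p,j}&=\big(\tau_j,[t]_p,[x-(t-t_p)\nabla\Phi(\xi)+\omega]_{p-j+m}\big).
\end{align*}
The first partition is refined as $p$ decreases, and the second as $j$ increases. Write conditional mutual information as a difference of conditional entropies. By telescoping,
\[\sum_pI(\tau_{j+m};G'_{p-2m,j}\,|\,G'_{p,j})\le2dm^2,\qquad
\sum_jI([t]_{p-m};G''_{p,j+2m}\,|\,G''_{p,j})\le2m^2.\]
For large $n$, $\tau_{j+m}$ determines $\cb$ and $[t]_{p-m}$ determines $\ca$. Moreover $G'_{p-2m,j}$ determines $\ca$, and $Y$ up to $O(K^{-m})$, while $G''_{p,j+2m}$ determines $\cb$, and $Y-T\Xi$ up to $O(K^{-m})$. The inequalities of Pinsker and Cauchy--Schwarz therefore give, uniformly in $\omega$,
\[\sum_{0\le p\le2n}\ \sum_{0\le j\le n}\bE\big[\Delta_1(G'_{p,j})+\Delta_2(G''_{p,j})\big]\le C_K(n^{3/2}m+n^2K^{-m})=o(n^2).\]

Now average over $\omega\in[0,K^{3n})^d$. Where $\tau_j$ and $[t]_p$ are constant, $K^{p-j}Y$ and $x-tv_{\tau_j}$ differ by a constant. So $\bE\Delta_1(G_{p,j})$ and $\bE\Delta_1(G'_{p,j})$ have the same average. Next, $\bP(\mathsf G)\Delta_2(\mathsf G)$ changes by $O(\bP(\mathsf G\triangle\mathsf G'))$ when an event $\mathsf G$ is replaced by $\mathsf G'$. Hence
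\[\bE\Delta_2(G_{p,j})\le\bE\Delta_2(G''_{p,j})+C\,\bP(G_{p,j}\ne G''_{p,j}),\]
and the last probability is $O(K^{-m})$ on average. The first assertion follows, for a suitable $\omega$, from Markov's inequality.

On a regular atom let $\mu_\ca$ be the law of $Y$ given $\ca$, and $\nu_\cb$ the law of $Y-T\Xi$ given $\cb$. Write $\mu+w$ for a translate of a measure $\mu$, and $\mu\simeq\mu'$ if $\int\chi\,d(\mu-\mu')=O(\rho)$ for all $\chi\in\mathcal L$. Let the cells be heavy. Divide the expressions defining $\Delta_1,\Delta_2$ by $\bP(\ca)\bP(\cb)\ge\rho^{2d+2}$. Since $T\Xi=T_\ca\Xi_\cb+O(\rho)$ on the two cells, we find
\[\mu_\ca\simeq\nu_\cb+T_\ca\Xi_\cb .\]
Thus $\nu_{\cb'}\simeq\nu_\cb+T_\ca(\Xi_\cb-\Xi_{\cb'})$, and the same holds with $\ca'$. It follows that $\nu_\cb\simeq\nu_\cb+w$, and then that $\mu_{\ca''}\simeq\mu_{\ca''}+w$ for every heavy $\ca''$. Averaging over $\ca''$ gives \eqref{period}.
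\end{proof}

Let $P=\{2l+2,2l+3,2l+4:l\in\Lambda\}\cap[0,2k)$. Call a pair $(i,j)$ with $0\le j\le i$ \emph{bad} if
\[i+j\in P\quad\text{and}\quad h_i>\delta_i(\fv_j)+\eps .\]
The first condition forces $j<k$.

\begin{lemma}\label{bad}
Given $\eps$ and $J$, if $K$ is large and then $n$ is large, the expected number of bad pairs is at most $4dn^2/(\eps J)$.
\end{lemma}

\begin{proof}
We may discard the $O(n)$ pairs with $j=0$ or $i<j+2$. For each $j$ the sum $\sum_i\bE r_i(j,j^*)$ telescopes, and is at most $d(j^*-j)\le dn/J$. Since $0\preceq r_i(j,j^*)$, \eqref{tail} shows that the expected number of pairs with $r_i(j,j^*)>\eps/3$ is at most $3dn^2/(\eps J)+O(n^2/\ln K)$.

Fix $i,j$ with $1\le j\le i-2$ and $i+j<2k$. Fix also a type $\fv$ and $p=2l+2$ with $0\le i+j-p\le2$. Let $\varphi_\tau$ be given by Lemma \ref{test}. Since $j\le l+1$, the packet $Q_{l+1}$ determines $\tau_j$ and $[t]_p$, and determines $Y$ up to $O(1)$. So it allows $O(1)$ values of $G=G_{p,j}$, and
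\[\iota([t]_{2l}|Q_{l+1})\preceq\iota([t]_{2l}|G).\]
By \eqref{tail} and Lemmas \ref{test} and \ref{inv}, it now suffices to prove that on each regular atom of $G$ at least one of the events
\[\iota([t]_{p-2}|G)>\eps/2,\qquad\fv_j=\fv,\qquad\varphi_{\tau_j}(z)>K^{\eps/3}\]
has conditional probability $O(K^{-\eps/3})$.

If $|T_\ca-T_{\ca'}|<K^{-2}$ for all heavy time cells, these cells lie in two $K$-adic intervals of length $K^{p-2}$. The first event then has probability at most $\rho+2K^{-\eps/2}$. So we may assume that there are heavy $\ca,\ca'$ with $|T_\ca-T_{\ca'}|\ge K^{-2}$.

The children of $\tau_j$ which contain no heavy cell have total probability at most $\rho$. As $G$ is a function of $(z,\tau_j)$, the probability that one of them is significant at $z$ is at most $K^{2d}\rho$. So either the second event has probability at most $K^{-7}$, or there is a point of type $\fv$ at which every significant child contains a heavy cell. Assume the latter, and let $e_1,\dots,e_\ell$ and $V$ belong to that point.

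For each $e_\nu$ pick heavy cells $\cb,\cb'$ in the two children which define it, and put $e'_\nu=K(\Xi_\cb-\Xi_{\cb'})$. Since $j\ge1$, Taylor's formula gives $|e'_\nu-\Phi''(\xi_{\tau_j})e_\nu|\le3d$. By \eqref{span},
\[\Big|\sum c_\nu(e'_\nu-e_\nu)\Big|\le\frac1{50}\Big|\sum c_\nu e_\nu\Big|.\]
Hence the span $W$ of the $e'_\nu$ is within $1/50$ of $V$, and so it is close to $\fv$. The vectors $w_\nu=K^{-1}(T_\ca-T_{\ca'})e'_\nu$ satisfy \eqref{period}. They have length $O(1)$, and $|\sum c_\nu w_\nu|\ge K^{-3}\max|c_\nu|$. Let $\mathcal W$ be the set of their integer combinations of length at most $\frac12K^{i+j-p+1}$. This radius lies between $K/2$ and $K^3/2$, so the coefficients are at most $K^6$. Iterating \eqref{period} we get
\begin{equation}\label{lattice}
\bE\chi(Y)\le\sup_{y\in\R^d}\frac1{\#\mathcal W}\sum_{w\in\mathcal W}\chi(y+w)+O(K^6\rho),\qquad\chi\in\mathcal L .
\end{equation}

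Let $\Omega$ be the set of the $Y$-coordinates of all points of $\R^d\times[t]_p$ at which $\varphi_{\tau_j}>K^{\eps/3}$, and take $\chi=(1-\operatorname{dist}(\cdot,\Omega))_+$. Suppose that $\chi(y+w)\ne0$ and that $w'$ lies in the lattice cell $w+\sum_\nu[0,1)w_\nu$. Since $p\le i+j$, the set $(K^{p-j}(y+w'),t_p)+C\mathbb B_{\tau_j}$ contains a point at which $\varphi_{\tau_j}>K^{\eps/3}$. The lattice cells of the points of $\mathcal W$ are disjoint and have diameter $O(1)$. They lie in the ball of radius $K^{i+j-p+1}$ in $W$, and fill a fixed proportion of it. By admissibility the supremum in \eqref{lattice} is $O(K^{-\eps/3})$. Thus the third event has probability $O(K^{-\eps/3})$.
\end{proof}

\subsection*{\it Sums of sets of scales}
We need two combinatorial facts. The first is Green's arithmetic removal lemma \cite[Theorem 1.5]{Gr}, applied in a cyclic group of order $10n$: \emph{for every $\eps>0$ there is $\delta>0$ such that, if $A_1,A_2,A_3\subset\{0,\dots,2n\}$ and the equation $a_1+a_2=a_3$ has at most $\delta n^2$ solutions with $a_\nu\in A_\nu$, then all solutions can be destroyed by deleting at most $\eps n$ elements from each set.} The second is proved in \S\ref{app}.

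\begin{prop}\label{sum}
Let $0\le\zeta<1$. Let $U_1\supset\dots\supset U_d$ and $Z$ be finite unions of closed intervals in $[0,y]$. Assume that $Z$ contains the parts in $[0,y]$ of $\{2x:x\in U_1\}$ and of $U_\nu+U_{d+1-\nu}$, $1\le\nu\le d$. Assume also that
\[|Z\cap[x,y]|\le\zeta(y-x),\qquad0\le x\le y.\]
Then there is $\eta\in[y/2,y]$ with $\sum_{\nu=1}^d|U_\nu\cap[0,\eta]|\le\zeta\big((\tfrac d2-1)y+\eta\big)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{main}]
Given $\eps$, take $\delta$ from the removal lemma and choose $J\ge100d/(\eps^2\delta)$. Then take $K$ and $n$ large. By Lemmas \ref{alpha}, \ref{ball} and \ref{bad}, together with \eqref{tail} and Markov's inequality, there is an outcome with the following properties. First,
\begin{equation}\label{good1}
\alpha_0\le\eps n,\quad\log A\le\alpha_n+\eps n,\quad
\sum_{l<n}\big(\alpha_{l+1}-\alpha_l-2\beta1_\Lambda(l)\big)_+\le2\eps n .
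\end{equation}
Second, for each of the $1/\eps$ values of $k$ there are at most $\delta n^2/2$ bad pairs, and
\begin{equation}\label{good2}
\alpha_k\le\sum_{i<\eta}\min\{h_i,d_i\}+\gamma(2k-\eta)+4\eps n,\qquad k\le\eta\le2k.
\end{equation}
Fix this outcome. From now on $C$ depends only on $d$ and $\beta$.

Choose $k\in\{0,\eps n,2\eps n,\dots,n\}$ maximizing $\alpha_k-2\kappa k$. We claim that
\begin{equation}\label{claim}
\alpha_k\le2\kappa k+C\sqrt\eps\,n .
\end{equation}
The same bound then holds for $\alpha_n-2\kappa n$. So $A\le R^{\kappa+C\sqrt\eps}$ for large $R$, which proves the proposition.

We may assume $k>0$. By the choice of $k$ and \eqref{good1},
\begin{equation}\label{dense}
\#(\Lambda\cap[x,k))\ge(1-\zeta)(k-x)-C\eps n,\qquad0\le x\le k.
\end{equation}
For $1\le\nu\le d$ put $D_\nu=\{0\le i<2k:\min\{h_i,d_i\}>\nu-1+\eps\}$. Then
\begin{equation}\label{layer}
\min\{h_i,d_i\}\le\#\{\nu:i\in D_\nu\}+\eps.
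\end{equation}
Suppose that $i\in D_\nu$, $j\in D_{d+1-\nu}$, $j\le i$ and $i+j\in P$. Then $\dim\fv_j\ge d+1-\nu$, so $\delta_i(\fv_j)\le\nu-1$ and the pair is bad. The pair is also bad if $j\le i$, $i+j\in P$, and both indices belong to $D^\fv=\{i\in D_1:i<k,\ \fv_i=\fv\}$. By symmetry the removal lemma applies to each of the triples $(D_\nu,D_{d+1-\nu},P)$ and $(D^\fv,D^\fv,P)$. Their number depends only on $d$. We obtain a set $\mathcal N$ of at most $C\eps n$ integers which contains an entry of every solution.

Let $U_\nu$ be the union of the intervals $[i,i+1]$ with $i\in D_\nu\setminus\mathcal N$. Let $Z$ be obtained from $[0,2k]$ by deleting $(2l+3,2l+5)$ for each $l\in\Lambda$ with $\{2l+2,2l+3,2l+4\}\subset P\setminus\mathcal N$. Such an interval meets $[i+j,i+j+2]$ only if $i+j$ is one of these three numbers. So the inclusions required in Proposition \ref{sum} hold. By \eqref{dense},
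\[|Z\cap[x,2k]|\le\zeta(2k-x)+C\eps n,\qquad0\le x\le2k.\]
Let $\zeta'=\zeta+\sqrt\eps<1$, and choose $y\in[0,2k]$ minimizing $|Z\cap[0,y]|-\zeta'y$. Then $|Z\cap[x,y]|\le\zeta'(y-x)$ for $x\le y$. Also $|Z\cap[y,2k]|\ge\zeta'(2k-y)$, whence $2k-y\le C\sqrt\eps\,n$.

Apply Proposition \ref{sum} on $[0,y]$ with $\zeta'$, and move the resulting $\eta$ to the nearest integer in $[k,2k]$. By \eqref{good2} and \eqref{layer},
\[\alpha_k\le\zeta\big((d-2)k+\eta\big)+\gamma(2k-\eta)+C\sqrt\eps\,n .\]
The main term is affine in $\eta$. By \eqref{zeta} it is at most $2\kappa k$ at $\eta=k$ and at $\eta=2k$. This proves \eqref{claim}.
\end{proof}

\section{Necessary conditions}\label{lower}

For a finite set $F\subset[0,R]$ let $\mathcal M(F,R)$ be the supremum of
\[y^2\big|\{|x|\le CR:\max_{t\in F}|S^af(x,t)|>y\}\big|\]
over $y>0$ and over $f$ with $\|f\|_2=1$ and spectrum in $\{|\xi|\le C\}$. Here $C=C(a,d)$ is a large constant. The global estimate in Theorem \ref{suff}(ii), for some $s\ge0$ and applied to $f(\la\cdot)$, implies
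\begin{equation}\label{weak}
\mathcal M(F,R)\lesssim\la^{2s}\qquad\text{whenever }F\subset\la^aE,\ \la\ge1.
\end{equation}

\begin{lemma}\label{stein}
Let $s\ge0$. Suppose that, for a sequence of $\la\to\infty$, we have $R_\la\le\la$ and finite sets $F_\la\subset\la^aE\cap[0,R_\la]$ such that $\la^{-a}R_\la\to0$ and $\la^{-2s}\mathcal M(F_\la,R_\la)\to\infty$. Then there are $t_n\in E$ decreasing to $0$ and $f\in H^s$ such that $S^af(x,t_n)$ diverges on a set of positive measure.
\end{lemma}

\begin{proof}
The nonzero elements of $\bigcup\la^{-a}F_\la$ form a sequence $t_n$ decreasing to $0$. If $S^af(x,t_n)$ converges a.e. for all $f\in H^s$, then $\sup_n|S^af(\cdot,t_n)|$ is bounded from $H^s$ to weak $L^2$ on every compact set. This consequence of Nikishin's theorem is \cite[Proposition 3.1]{DS}, whose proof is the same in all dimensions. Apply it to $f(\la\cdot)$; the time $0$ may be included by continuity. We get $\mathcal M(F_\la,R_\la)\lesssim\la^{2s}$, a contradiction.
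\end{proof}

When $a=2$ we may, after a fixed dilation of $x$ and $\xi$, work with
\[u(x,t)=\int e(x\cdot\xi+t|\xi|^2)g(\xi)\,d\xi.\]

\begin{lemma}\label{gal}
Let $a=2$, let $g$ be supported in $[0,3]^d$ with $\|g\|_2=1$, and let $\Omega\subset[-R,R]^d$. Assume that $|u|^2\gtrsim|\Omega|^{-1}$ on $\Omega\times F$, and that for each $t\in F$
\begin{equation}\label{overlap}
\sum_{t'\in F\setminus\{t\}}\int_{[1,2]^d}\frac{|\Omega\cap(\Omega+(t-t')\theta)|}{|\Omega|}\,d\theta\lesssim1.
\end{equation}
Then $\mathcal M(F,R)\gtrsim\#F$.
\end{lemma}

\begin{proof}
For some $\theta$ we have $\|\sum_{t\in F}1_{\Omega+t\theta}\|_2^2\lesssim\#F\,|\Omega|$. By the Cauchy--Schwarz inequality the union of the sets $\Omega+t\theta$ has measure $\gtrsim\#F\,|\Omega|$. Translating $g$ by $-\theta/2$ replaces $|u(x,t)|$ by $|u(x-t\theta,t)|$.
\end{proof}

Our sets $\Omega$ will be products. To verify \eqref{overlap} we use that, for $\Omega_1\subset\R$,
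\begin{equation}\label{density}
\int_1^2\frac{|\Omega_1\cap(\Omega_1+b\theta)|}{|\Omega_1|}\,d\theta\le\sup_{|I|=|b|}\frac{|\Omega_1\cap I|}{|I|}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{nec}]
Assume (a). Let $\la$ and $T$ be powers of $q$, let $R\in\{\la,\la^2\}$ and $1\le T\le R$, and put $F=\la^2E\cap T\Z\cap[0,R]$. Then $\#F\approx(R/T)^\beta$, and $\#(F\cap I)\lesssim(|I|/T)^\beta$ if $|I|\gtrsim T$. With a small constant $c$ put
\begin{alignat*}{2}
\Theta_0&=[0,cR^{-1/2}],&\Omega_0&=[0,R^{1/2}],\\
\Theta_1&=(T^{-1/2}\Z\cap[0,1])+[0,c/R],&\qquad\Omega_1&=(T^{1/2}\Z+[0,c])\cap[0,R].
\end{alignat*}
For $\xi\in\Theta_\nu$, $x\in\Omega_\nu$ and $t\in F$, the phase $x\xi+t\xi^2$ is within $O(c)$ of an integer. Moreover $|\Theta_\nu||\Omega_\nu|\approx1$. Let $g$ be the normalized indicator of a product of $d$ sets $\Theta_\nu$, and let $\Omega$ be the corresponding product of the $\Omega_\nu$. Then $|u|^2\gtrsim|\Omega|^{-1}$ on $\Omega\times F$. By \eqref{density} each factor $\Omega_1$ contributes $O(T^{-1/2})$ to a term of \eqref{overlap}. A factor $\Omega_0$ contributes at most $1$, and contributes $0$ if $|t-t'|>R^{1/2}$.

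For $\Omega=\Omega_1^d$ the sum in \eqref{overlap} is $O((R/T)^\beta T^{-d/2})$, and we take $T\approx R^{2\beta/(d+2\beta)}$. For $\Omega=\Omega_0\times\Omega_1^{d-1}$ we take $T\approx R^{\beta/(d-1+2\beta)}$, and the sum is $O((R^{1/2}/T)^\beta T^{-(d-1)/2})$. In both cases \eqref{overlap} holds, and the better choice gives
\[\mathcal M(F,R)\gtrsim(R/T)^\beta\approx R^{2s_d(\beta)}.\]
Now use Lemma \ref{stein} with $R=\la$, and \eqref{weak} with $R=\la^2$.

Assume (b), so that $s_1(\beta)=\beta/4$. For $1\le R\le\la^a$ let $F$ be a maximal $R^{1/2}$-separated subset of $\la^aE\cap[0,R]$. By regularity $\#F\approx R^{\beta/2}$. Let $\|f\|_2=1$, with $\widehat f$ a multiple of the indicator of $[1,1+cR^{-1/2}]$. Then $|S^af(x,t)|^2\gtrsim R^{-1/2}$ if $|x+at|\le R^{1/2}$ and $0\le t\le R$. For $t\in F$ these intervals have bounded overlap, so $\mathcal M(F,R)\gtrsim R^{\beta/2}$. Use Lemma \ref{stein} with $R=\la$ if $a>1$, and with $R=\la^{a-\eps}$ if $a<1$. For the global statement use \eqref{weak} with $R=\la^a$.
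\end{proof}

\section{The case of the quasi-Assouad dimension}\label{qA}

The periodic example of \S\ref{lower} needs one long range of scales on which the times do not branch. We now divide this range into many short pieces, which the quasi-Assouad dimension does not detect.

\begin{prop}\label{multi}
Let $a=2$, $d\ge1$ and $0<\gamma<\frac d{d+2}$. There is a sequence decreasing to $0$, of quasi-Assouad dimension at most $\gamma$, along which a.e. convergence fails in $H^s$ whenever $0\le s<\gamma/2$.
\end{prop}

Since $s_d(\gamma)<\gamma/2$, the Assouad dimension in Theorem \ref{suff} cannot be replaced by the quasi-Assouad dimension for any $d$.

\begin{proof}
Fix $m\ge1$; for now constants may depend on $m$. Let $c=c(m)$ be small, let $H$ be a large integer, and put $Q=\lceil H^{d/\gamma}\rceil$ and $R=Q^m$. With integer digits, and sums over $0\le l<m$, let
\begin{align*}
F&=\Big\{H^2\sum t_lQ^l:0\le t_l<H^d\Big\},\\
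\Theta_1&=\Big\{H^{-1}\sum\xi_lQ^{-l}:0\le\xi_l<H\Big\}+[0,c/R],\\
\Omega_1&=\Big\{H\sum x_lQ^l:0\le x_l<cQ/H\Big\}+[0,c].
\end{align*}
Then $F,\Omega_1\subset[0,R]$ and $|\Theta_1||\Omega_1|\approx1$. Expand $x\xi+t\xi^2$ on these sets. The terms $x_l\xi_{l'}Q^{l-l'}$ are integers or at most $c$. The terms $t_l\xi_{l'}\xi_{l''}Q^{l-l'-l''}$ are integers or at most $H^{d+2}/Q$, which tends to $0$ as $H\to\infty$. The remaining terms are $O(c)$. So the first hypothesis of Lemma \ref{gal} holds for $\Omega=\Omega_1^d$ and the normalized indicator of $\Theta_1^d$.

Given $t\in F$, at most $H^{d(l+1)}$ elements $t'$ have their highest digit different from that of $t$ in position $l$. For these $|t-t'|\ge HQ^l$. In intervals of at least this length $\Omega_1$ has density $O(H^{-l-1})$. Thus \eqref{density} gives \eqref{overlap}, and $\mathcal M(F,R)\gtrsim H^{dm}\approx R^\gamma$.

Choose $H=H_m$ so large that $\mathcal M(F_m,R_m)\ge R_m^{\gamma-1/m}$ and $R_m\ge R_{m-1}^2$. Let $E=\bigcup_mR_m^{-2}F_m$. Lemma \ref{stein}, with $\la=R_m$, gives the divergence. By counting digits in base $Q$,
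\[N(F_m\cap I,r)\le CR_m^{2/m}(|I|/r)^\gamma,\qquad0<r\le|I|,\]
with an absolute constant. In estimating $N(E\cap I,\delta)$, the pieces with $R_m\ge1/\delta$ lie in $[0,\delta]$. There are $O(\ln(2/\delta))$ other pieces, and for them $R_m^{2/m}\le C_\eps\delta^{-\eps}$. Hence $E$ has quasi-Assouad dimension at most $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quasi}]
The localization in the proof of Theorem \ref{suff} leads to sets $F\subset[0,R]$, $R\approx\la$, which satisfy \eqref{cover} with $\beta=1$, for every $\eps'>0$ and a suitable $C_0$. Proposition \ref{main} applies with $\kappa=\max\{\gamma/2,1/3\}$. Also $F$ is covered by $O(R^{\gamma+\eps})$ unit intervals, so Sobolev embedding in $t$ gives $\int\sup_F|u|^2\lesssim R^{\gamma+\eps}$. Since $\min\{\gamma,\kappa\}=2s^*$, this proves the positive part.

For $s<\gamma/4$ the negative part follows from Theorem \ref{nec}(a). For $s<\min\{\gamma/2,1/6\}$ it follows from Proposition \ref{multi}, applied with a number between $2s$ and $\min\{\gamma,1/3\}$.
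\end{proof}

\section{Appendix: Proof of Proposition \ref{sum}}\label{app}

Closed intervals are allowed to be single points.

\begin{lemma}\label{mann}
Let $0\le\zeta<1$, and let $A,B\subset[0,y]$ be finite unions of closed intervals, both containing $0$. Suppose that $Z\supset(A+B)\cap[0,y]$ and that $|Z\cap[x,y]|\le\zeta(y-x)$ for $0\le x\le y$. Then $|A|+|B|\le\zeta y$.
\end{lemma}

\begin{proof}
Put $B'=y-B$ and $Z'=y-Z$. Then $|Z'\cap[0,r]|\le\zeta r$ for $r\le y$, and $b-a\in Z'$ whenever $a\in A$, $b\in B'$ and $a\le b$. As $\zeta<1$, the set $A\cap B'$ contains no interval of positive length. Since $0\in A$ and $y\in B'$, we can choose
\[0=a_1\le b_1\le a_2\le\dots\le b_m\le a_{m+1}=y,\]
with $a_\nu\in A$ and $b_\nu\in B'$ for $\nu\le m$, so that up to finite sets $A\subset\bigcup[a_\nu,b_\nu]$ and $B'\subset\bigcup[b_\nu,a_{\nu+1}]$. Now
\begin{align*}
b_\nu-(A\cap[a_\nu,b_\nu])&\subset Z'\cap[0,b_\nu-a_\nu],\\
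(B'\cap[b_\nu,a_{\nu+1}])-a_\nu&\subset Z'\cap[b_\nu-a_\nu,a_{\nu+1}-a_\nu].
\end{align*}
The two sets on the left thus have total measure at most $\zeta(a_{\nu+1}-a_\nu)$. Sum in $\nu$.
\end{proof}

To prove Proposition \ref{sum} we may assume $y=1$. Write $H(x)=\sum_\nu|U_\nu\cap[0,x]|$ and $Z(x)=|Z\cap[0,x]|$. We seek $\eta\in[1/2,1]$ with
\begin{equation}\label{goal}
H(\eta)\le\tfrac{d-1}2\zeta+\zeta(\eta-\tfrac12).
\end{equation}
Let $x_0$ be the largest point of $[0,1/2]$ with $H(x_0)\le\frac{d-1}2Z(2x_0)$. If $x_0=1/2$, take $\eta=1/2$. Otherwise $x_0\in U_d$. Indeed, off the closed set $U_d$ we have $H'(x)\le(d-1)1_{U_1}(x)\le(d-1)1_Z(2x)$ for almost every $x\le1/2$, so the inequality would persist to the right of $x_0$. Thus $x_0$ belongs to every $U_\nu$. Put $L=1-2x_0$.

If $d=1$, then $H(x_0)=0$. Apply Lemma \ref{mann} on $[0,L]$, with $A=B=(U_1-x_0)\cap[0,L]$ and with $Z-2x_0$. It gives $H(1-x_0)\le\zeta L/2$, which is \eqref{goal} for $\eta=1-x_0$.

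Let $d\ge2$. Choose $r\in(0,L]$ minimizing $|Z\cap[2x_0,2x_0+r]|/r$; this ratio is continuous, and constant near $0$. Let $\zeta_1$ be the minimum and let $\mu=|Z\cap[2x_0,1]|$. Then $\zeta_1\le\mu/L\le\zeta$. By minimality $Z-2x_0$ satisfies the density hypothesis of Lemma \ref{mann} on $[0,r]$, with constant $\zeta_1$. Apply that lemma to the parts in $[0,r]$ of $U_\nu-x_0$ and $U_{d+1-\nu}-x_0$, and sum in $\nu$. With $\eta=x_0+r$ we obtain
\[H(\eta)-H(x_0)\le\tfrac d2\zeta_1r.\]
If $2r\le L$, the right side is at most $\frac d4(Z(2\eta)-Z(2x_0))$. As $\frac d4\le\frac{d-1}2$, this contradicts the maximality of $x_0$. Hence $\theta=r/L\in(1/2,1]$ and $\eta\in(1/2,1]$. Finally
\[H(\eta)\le\tfrac{d-1}2Z(2x_0)+\tfrac d2\theta\mu
=\tfrac{d-1}2Z(1)+\tfrac{1-d(1-\theta)}2\mu
\le\tfrac{d-1}2\zeta+(\theta-\tfrac12)\zeta L .\]
Since $(\theta-\frac12)L=\eta-\frac12$, this is \eqref{goal}. \qed

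\end{document}
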